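\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\ue}{\underline\eta}

\begin{document}
\title[A spin system with rapid stirring]{A spin system with rapid stirring:\\ Phase coexistence in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study spin flip dynamics on $\Z^d$ superposed with stirring at rate $N^2$, when the limiting reaction-diffusion equation has two stable states of equal depth. Let $d\ge3$. We prove that every attractive, symmetric, strictly positive flip rate of this kind has an arbitrarily small finite range perturbation, independent of $N$ and with the same limiting equation, for which the process has two stationary measures for all large $N$. Coexistence survives any further change of the rates of size $N^{-2}$. The proof uses a specific entropy bound to control the speed of a front up to an error of order $N^{-2}$.
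\end{abstract}

\section{Introduction}

This paper is about the stationary measures of a spin system on $\Z^d$ in which a flip dynamics, with fixed strictly positive rates of finite range, competes with the exchange of neighbouring spins at a large rate $N^2$.

\smallskip\noindent
The model is due to De Masi, Ferrari and Lebowitz \cite{dfl1,dfl2}. They showed that, on the space scale $N$, the density solves
\begin{equation}\label{rde}
\partial_tu=\Delta u+F(u),
\end{equation}
where $F$ is a polynomial computed from the flip rates. If $F$ is bistable, \eqref{rde} has two stable constant solutions $u_-<u_+$. A question as old as the model is whether they can correspond to \emph{two stationary measures} of the particle system when $N$ is large but finite. The equation alone cannot decide this. Droplets of either phase and of every size appear somewhere in $\Z^d$, and their fate is settled on scales much larger than $N$.

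\smallskip\noindent
When the two wells have different depths, the travelling wave of \eqref{rde} moves, and the block arguments of Durrett and Neuhauser \cite{dn} show that the deeper phase invades. In this regime Brassesco, Presutti, Sidoravicius and Vares \cite{bpsv} proved ergodicity for a one-dimensional model. When the depths are equal, interfaces move by mean curvature on suitable scales \cite{ks,hd}. Huang and Durrett \cite{hd} point to the existence of two stationary measures as a possible consequence, which they leave open. Recent work on the stationary state \cite{gjmm,clt} concerns a torus, where it is unique. To our knowledge, no fixed positive rates were known, in any dimension, for which non-uniqueness holds at arbitrarily fast stirring.

\smallskip\noindent
Our goal is to show that such rates exist in every dimension $d\ge3$, and that they are found arbitrarily close to any attractive, symmetric rates with wells of equal depth (Theorem \ref{main}). We add two small mechanisms: a spin copies the maximum of two spins placed symmetrically about it in direction $e_1$, or the minimum of two spins placed likewise in direction $e_2$. This does not change $F$. It does give a front normal to $e_1$ a speed of order $N^{-2}$ in favour of $u_+$, and a front normal to $e_2$ a speed of the same order in favour of $u_-$. Each phase then erodes droplets of the other. That direction-dependent speeds produce robust coexistence is the mechanism of Toom \cite{toom} and of Bennett and Grinstein \cite{bg}; see \cite{lge} for simulations of a reaction model. The anisotropy is essential to our proof. The case $d=2$, and rates with all the symmetries of the lattice such as those of \cite{hd}, remain open.

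\smallskip\noindent
The difficulty is the size of the effect. The speed is of the same order as the correlations created by the flips, and for $d=3$ it is far below the density fluctuations, of order $N^{-3/2}$. The error in \eqref{rde} must therefore be bounded by a constant times $N^{-2}$, with no logarithmic loss, locally in space and for polynomially long times.

\smallskip\noindent
Our key tools come from Kuoch, Mourragui and Saada \cite{kms}, who build on \cite{fritz,lm}. They measure entropy against a product measure that is not stationary, and localise it by summing the entropies of the marginals on increasing boxes with exponential weights. They then pass from a large finite volume to infinite volume by coupling. Their bound on the specific Dirichlet form is of order $N^{d-2}$. We bring it down to $N^{d-4}$, also for the process conditioned on a rare event. For this we let the reference measure follow the front, as in \cite{yau}, and we use a weighted multiscale version of the flow estimate of Jara and Menezes \cite{jm}. The flips dissipate entropy as in \cite{gjmm}, and conditioning is handled by an inequality of the type studied in \cite{hpst}. The reference profile is a subsolution in the manner of Fife and McLeod \cite{fm}. A small feedback term, compatible with the order of configurations, keeps an auxiliary process close to it.

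\smallskip\noindent
Section \ref{sec:model} describes the model and Section \ref{sec:results} contains the results. The proof is outlined in Section \ref{sec:outline}. Section \ref{sec:entropy} treats the specific entropy, Section \ref{sec:finite} the process in large finite volume, Section \ref{sec:profiles} the expanding profiles, and Section \ref{sec:infinite} the passage to $\Z^d$.

\section{Description of the model}\label{sec:model}

\subsection{The infinitesimal generator}
For $\eta\in\{0,1\}^{\Z^d}$, let $\eta^x$ be $\eta$ with the spin at $x$ flipped, and $\eta^b$ be $\eta$ with the spins at the ends of the nearest neighbour bond $b$ exchanged. A \emph{flip rate} is a cylinder function $c\ge0$, and $c_x$ is its translate to $x$. For an integer $N$, the process with flip rate $c$ has generator
\begin{equation}\label{gen}
\mathfrak L_Nf(\eta)=N^2\sum_b\big[f(\eta^b)-f(\eta)\big]+\sum_xc_x(\eta)\big[f(\eta^x)-f(\eta)\big].
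\end{equation}
See \cite{lig} for its construction. Write $c=(1-\eta(0))c^++\eta(0)c^-$, with $c^\pm$ independent of $\eta(0)$. The rate is \emph{attractive} if $c^+$ is nondecreasing and $c^-$ is nonincreasing. With $\nu_u$ the Bernoulli measure of density $u$, the reaction term in \eqref{rde} is
\[
F(u)=\int(1-2\eta(0))\,c(\eta)\,d\nu_u .
\]

\subsection{The flip rates}
We fix $d\ge3$ and a flip rate $c^0$ such that:
\begin{itemize}
\item[(A1)] $c^0$ is attractive and $c_*:=\min c^0>0$;
\item[(A2)] $c^0$ is invariant under the reflection $x\mapsto-x$;
\item[(A3)] its reaction term $F$ has exactly three zeros $u_-<u_0<u_+$ in $[0,1]$, with $F'(u_\pm)<0$ and $\int_{u_-}^{u_+}F=0$.
\end{itemize}
An example is the noisy majority vote, where $c^0$ equals $h\in(0,1/4)$ plus the indicator that $\eta(0)$ disagrees with the majority in $\{0,\pm e_1,\dots,\pm e_d\}$. There $F$ is odd about $1/2$ and convex on $[0,1/2]$, with $F(0)>0$ and $F'(1/2)>0$.

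For integers $R\ge K\ge1$, put $\delta=K/R^2$ and
\begin{equation}\label{rates}
c=c^0+\delta\,\mathbf 1\{\eta(0)\ne\eta(Re_1)\vee\eta(-Re_1)\}+\delta\,\mathbf 1\{\eta(0)\ne\eta(Re_2)\wedge\eta(-Re_2)\}.
\end{equation}
The rate $c$ satisfies (A1)--(A3) with the same $F$, because $(2u-u^2)+u^2-2u=0$. Note that $\delta\le\delta R\le1$. This is what makes our constants uniform in $K$ and $R$.

\section{The results}\label{sec:results}

\subsection{Phase coexistence in $\Z^d$}
\begin{theorem}\label{main}
Let $d\ge3$ and let $c^0$ satisfy (A1)--(A3). There is $K_1$ such that, for all $R\ge K\ge K_1$ and $\varepsilon>0$, the following holds for all large $N$. If $\tilde c$ is any flip rate with $\|\tilde c-c\|_\infty\le N^{-2}$, where $c$ is given by \eqref{rates}, then the process with flip rate $\tilde c$ has translation invariant stationary measures $\mu^+$ and $\mu^-$ with
\[
\mu^+\{\eta(0)=1\}\ge u_+-\varepsilon,\qquad\mu^-\{\eta(0)=1\}\le u_-+\varepsilon .
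\]
\end{theorem}

\begin{remark}\rm
Taking $\tilde c=c$ gives one rate for which the process is not ergodic for any large $N$. Since $\|c-c^0\|_\infty\le2K/R^2$, it can be chosen as close to $c^0$ as we wish. The rate $\tilde c$ need not be attractive or symmetric. For instance, adding $N^{-2}$ to $c^+$ makes the wells unequal and does not destroy coexistence.
\end{remark}

\subsection{Notation}
The \emph{lower process} $\ue_t$ has the attractive flip rate $c-(1-2\eta(0))N^{-2}$. Under basic coupling it stays below the process with rate $\tilde c$.

We shall run it on $\T=(\Z/M\Z)^d$, with $N^2\le M\le N^7$. Distances are in the sup norm. Let $\ell_0$ be the power of two in $[N^{1/4},2N^{1/4})$. We assume that $\ell_0$ divides $M$, and call \emph{blocks} the cubes $\ell_0v+\{0,\dots,\ell_0-1\}^d$. The average of a function $f$ on a block $B$ is $f(B)$.

Let $\Delta_Nf(x)=N^2\sum_{y\sim x}(f(y)-f(x))$ and $P_t=e^{t\Delta_N}$. For $\rho:\T\to[0,1]$, let $\nu_\rho$ be the product measure with means $\rho(x)$, and set
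\[
j_x(\eta)=(1-2\eta(x))c_x(\eta),\qquad\mathbb F(\rho)(x)=\int j_x\,d\nu_\rho .
\]
An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-p})$ for every $p$, uniformly in $M$, the time horizon, the profile and the initial configuration.

\subsection{A lower bound in large finite volume}
Given $\rho_*\in(0,1/2)$, $\Gamma\ge1$ and a function $m(t)>0$, we call $\rho:[0,T]\times\T\to[\rho_*,1-\rho_*]$ \emph{admissible} if:
\begin{itemize}
\item[(P1)] $\rho$ is $C^1$ in $t$, depends on $x$ only through $x_1$, and $|\rho(t,x+e_1)-\rho(t,x)|\le1/(\rho_*N)$;
\item[(P2)] the residual $r:=\Delta_N\rho+\mathbb F(\rho)-\partial_t\rho$ satisfies $m(t)\le r(t,x)\le c_*/2$;
\item[(P3)] the propagator $\Pi_1(t,s)$ of the one-dimensional operator $\Delta_N+F'(\rho(t,\cdot))$ has norm at most $\Gamma$ on $\ell^2(\Z/M\Z)$ when $0\le t-s\le2N^{2/3}$.
\end{itemize}

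\begin{theorem}\label{track}
There are $\beta_*,m_*>0$ and $K_*\ge2$, depending only on $c^0,d,\rho_*$, with the following property. Fix $K,R,\Gamma$ and
\[
m(t)=m_0e^{-\beta t}+K_0N^{-2},\qquad0<\beta\le\beta_*,\quad0<m_0\le m_*,\quad K_0\ge K_* .
\]
Let $T\in[N^2,N^3]$ be an integer and let $\rho$ be admissible. If $\ue_0(B)\ge\rho(0,B)$ for every block $B$, then w.o.p.\ $\ue_T(B)\ge\rho(T,B)-N^{-1/(d+3)}$ for every block $B$.
\end{theorem}

The point is that $K_*$ does not depend on $K$, whereas the gain from \eqref{rates} is proportional to $KN^{-2}$.

From now on $C$ denotes constants depending only on $c^0,d,\rho_*$. Constants $C'$ may also depend on the other fixed parameters. The integer $N$ is large in terms of all of them.

\section{Outline of the proof of Theorem \ref{main}}\label{sec:outline}

The proof has three parts.

\smallskip\noindent
$\bullet$ In the first part we prove Theorem \ref{track} by constructing a process $\xi_t\le\ue_t$ that follows $\rho$. By removing particles, choose $\xi_0\le\ue_0$ so that
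\begin{equation}\label{init}
\Big|\sum_{x\in B}\big(\xi_0(x)-\rho(0,x)\big)\Big|\le1\quad\text{for every block }B .
\end{equation}
The process $\xi$ is stirred at rate $N^2$ and flips at $x$ at rate
\begin{equation}\label{ctrl}
c_x(\xi)-(1-2\xi(x))\big(r(t,x)+\tilde g_t(x)\big),
\end{equation}
where $\tilde g$ is predictable and $|\tilde g_t|\le m(t)/2$. By (P2) these rates are at least $c_*/4$, and $r+\tilde g\ge N^{-2}$. Hence basic coupling gives $\xi_t\le\ue_t$ for all $t$. The field $w=\xi-\rho$ satisfies
\begin{equation}\label{lin}
dw_t=\big[(\Delta_N+F'(\rho))w_t+V_t-\tilde g_t\big]dt+d\cM_t,\qquad V(x)=j_x(\xi)-\mathbb F(\rho)(x)-F'(\rho(x))w(x),
\end{equation}
where $\cM_t(x)$ is the Dynkin martingale of $\xi_t(x)$.

We now choose $\tilde g$. Let $\Pi(t,s)$ be the propagator of $\Delta_N+F'(\rho)$ on $\T$. For functions $h,\hat h$ on $\R_+$ put
\begin{equation}\label{Y}
Y_t[h,\hat h]=h(t)\Pi(t,0)w_0+\int_0^th(t-s)\Pi(t,s)V_s\,ds+\int_0^t\hat h(t-s)\Pi(t,s)\,d\cM_s .
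\end{equation}
Fix a smooth $\chi:\R_+\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\hat\chi(t)=\chi(tN^{-2/3})$. Set $g_t=-Y_t[\chi',\hat\chi']$, and let $\tilde g_t(x)$ be $g_t(x)$ truncated to $[-m(t)/2,m(t)/2]$. As $g_t$ depends only on the trajectory up to time $t-1$, this defines $\xi$ by induction on unit time intervals. Differentiating \eqref{Y} shows that $Y[\chi,\hat\chi]$ solves \eqref{lin} with $g$ in place of $\tilde g$. Therefore
\begin{equation}\label{rep}
w_t=Y_t[\chi,\hat\chi]\quad\text{as long as }|g_s|\le m(s)/2\text{ for all }s\le t .
\end{equation}
In words, the feedback cancels each nonlinear error after two units of time, and each martingale increment after time $2N^{2/3}$.

The main estimate concerns $V$. Let $p_\ell$ be the uniform probability on $\{0,\dots,\ell-1\}^d$, and write
\[
w^\ell(y)=\sum_vp_\ell(v)w(y+v),\qquad\|w\|_{(\ell)}=\max_y|w^\ell(y)| .
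\]
Let $\ell_1$ and $\ell_2$ be the largest powers of two not exceeding $\sqrt N$ and $\iota N$, with $\iota$ as in the next lemma.

\begin{lemma}[replacement]\label{repl}
There are $\iota\in(0,1/16]$, $\kappa\in(0,1/2]$ and $\gamma\in(0,1]$, depending only on $c^0,d,\rho_*$, such that the following holds. Fix $t\le T$ and $z\in\T$, and let $W(x)=e^{-\kappa|x-z|/N}$. Let $\psi_s(x)$, $s\in[(t-2)_+,t]$, and $\bar w(s)$, $s\in[0,t]$, be deterministic. Put
\[
[\psi]=N^d\sup_{s,x}\frac{|\psi_s(x)|}{W(x)},\qquad I(\psi)=\int_{(t-2)_+}^t\sum_x\psi_s(x)V_s(x)\,ds .
\]
Outside an event of probability at most $4e^{-\sqrt N}$, the following implications hold.
\begin{itemize}
\item[(i)] If $\|w_s\|_{(\ell_2)}\le\bar w(s)$ for all $s\le t$, then
\[
|I(\psi)|\le C[\psi]\Big\{e^{-\gamma t}+N^{-2}+\int_0^te^{-\gamma(t-s)}\big(m(s)^2+\bar w(s)^2\big)ds\Big\}.
\]
\item[(ii)] If $\|w_s\|_{(\ell_1)}\le\bar w(s)$ for all $s\le t$, then
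\[
|I(\psi)|\le C[\psi]N^{-1/2}+C\int_{(t-2)_+}^t\|\psi_s\|_1\,\bar w(s)\,ds .
\]
\end{itemize}
\end{lemma}

This is proved in Section \ref{sec:entropy}. Theorem \ref{track} follows from it by a bootstrap in Section \ref{sec:finite}.

\smallskip\noindent
$\bullet$ In the second part we construct admissible profiles and obtain the following statement, proved in Section \ref{sec:profiles}.

\begin{proposition}\label{expand}
There are $K_1$ and $\varepsilon_1>0$ such that the following holds for $R\ge K\ge K_1$ and $0<\varepsilon\le\varepsilon_1$. Let $T=N^3$, and let $M\in[N^6,N^7]$ and $L\in[N^{3/2},2N^{3/2}]$ be multiples of $\ell_0$. Consider the lower process on $\T$.
\begin{itemize}
\item[(a)] For any initial configuration, w.o.p.\ $\ue_T(B)\ge u_--\varepsilon$ for all blocks.
\item[(b)] Suppose that $\ue_0(B)\ge u_--\varepsilon$ for all blocks, and $\ue_0(B)\ge u_+-\varepsilon$ for the blocks in $\{-L\le x_1<L\}$. Then w.o.p.\ $\ue_T(B)\ge u_+-\varepsilon$ for the blocks in $\{-2L\le x_1<2L\}$.
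\end{itemize}
\end{proposition}

\noindent
$\bullet$ In the third part, Section \ref{sec:infinite}, we couple the processes on $\Z^d$ and on tori, and compare with a cellular automaton to which Toom's theorem applies.

\section{Specific entropy, Dirichlet forms and proof of Lemma \ref{repl}}\label{sec:entropy}

\subsection{Specific entropy: Definitions and results}
Fix $t$ and $z$. Let $\mathbb P$ be the law of $\xi$. Let $\mathbb Q$ be a probability whose density with respect to $\mathbb P$ is bounded above and away from zero, and whose relative entropy satisfies $H(\mathbb Q|\mathbb P)\le\sqrt N$. At a time $s>0$, usually omitted from the notation, let $\mu$ be the law of $\xi_s$ under $\mathbb Q$ and let $\nu=\nu_{\rho(s)}$. The probabilities $\mu(\xi)$ are positive and Lipschitz in $s$.

For $\Lambda\subset\T$, let $f_\Lambda$ be the density of the marginal of $\mu$ on $\Lambda$ with respect to $\nu$. Write $f^b(\xi)=f(\xi^b)$ and $f^x(\xi)=f(\xi^x)$. For $b\subset\Lambda$ and $x\in\Lambda$, define
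\[
H_\Lambda=\int f_\Lambda\log f_\Lambda\,d\nu,\qquad D_b(\Lambda)=\int\Big(\sqrt{f^b_\Lambda}-\sqrt{f_\Lambda}\Big)^2d\nu,\qquad G_x(\Lambda)=\int\Big(\sqrt{f^x_\Lambda}-\sqrt{f_\Lambda}\Big)^2d\nu .
\]
By convexity these are nondecreasing in $\Lambda$. For $n\ge0$ let
\[
\Lambda_n=\{x:|x-z|\le n\},\qquad a_n=(1-e^{-\kappa/N})e^{-\kappa n/N}.
\]
Then $W(x)=\sum_{n:\,x\in\Lambda_n}a_n$. The \emph{specific entropy} and the \emph{specific Dirichlet forms} are
\[
\cS=\sum_na_nH_{\Lambda_n},\qquad\cD=\sum_na_n\sum_{b\subset\Lambda_n}D_b(\Lambda_n),\qquad\cG=\sum_na_n\sum_{x\in\Lambda_n}G_x(\Lambda_n),\qquad\cE=N^2\cD+\cG .
\]
Put $|W|=\sum_xW(x)$, which is of order $N^d$ once $\kappa$ is fixed. The logarithmic Sobolev inequality for product measures \cite{blm} and the bound $H_\Lambda\le C|\Lambda|$ give
\begin{equation}\label{lsi}
\cS\le C\cG,\qquad\cS\le C|W| .
\end{equation}

\begin{theorem}\label{dirichlet}
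There are $\iota,\kappa,\gamma$, depending only on $c^0,d,\rho_*$, such that
\[
\int_0^te^{-\gamma(t-s)}\cE\,ds\le CN^d\Big\{e^{-\gamma t}+N^{-2}+\int_0^te^{-\gamma(t-s)}\big(m(s)^2+E_\mu\|w\|_{(\ell_2)}^2\big)ds\Big\}.
\]
\end{theorem}

\subsection{Specific entropy: Tools}
Until $\kappa$ is chosen, the constants $C$ do not depend on $\kappa\in(0,1/2]$.

Let $\bar G_x=G_x(\Lambda_{|x-z|+2N})$. For a bond $b=\{x,y\}$ with $|x-z|\le|y-z|$, let $W(b)=W(y)$ and
\[
\cE_b=N^2D_b(\Lambda_{|x-z|+2N})+\bar G_x+\bar G_y .
\]
The weights $a_n$ with $n\ge|x-z|+2N$ add up to $e^{-2\kappa}W(x)$. So monotonicity in $\Lambda$ gives
\begin{equation}\label{loc}
\sum_bW(b)\cE_b\le C\cE .
\end{equation}

For a finite set $A$ put $w_A(x)=\prod_{v\in A}w(x+v)$, and expand
\begin{equation}\label{expj}
j_x(\xi)=\mathbb F(\rho)(x)+\sum_{A\ne\emptyset}j_A(x)w_A(x).
\end{equation}
The number of sets $A$ that occur, their cardinalities, and the coefficients $j_A$ are bounded by $C$. From (P1) and $\delta R\le1$ we get
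\begin{equation}\label{deg1}
\sum_v|v|\max_x|j_{\{v\}}(x)|\le C,\qquad\Big|\sum_vj_{\{v\}}(x)-F'(\rho(x))\Big|\le\frac CN .
\end{equation}

\begin{lemma}\label{ibp}
We have $|E_\mu w(x)|\le C\bar G_x^{1/2}$. If $b=\{x,y\}$, and $h$ depends only on sites within distance $N$ of $b$ other than $x$ and $y$, then
\[
\big|E_\mu[h\,(w(x)-w(y))]\big|\le CN^{-1}\big(\cE_b\,E_\mu h^2\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
On any probability space, if $EZ=0$ and $f\ge0$, then
\[
|E[fZ]|=\big|E\big[(f-(E\sqrt f)^2)Z\big]\big|\le2\|Z\|_\infty\big(Ef\cdot\operatorname{Var}\sqrt f\big)^{1/2}.
\]
This gives the first bound. For the second, write $w(x)-w(y)=Z_1+Z_2$ with $Z_2=E_\nu[w(x)-w(y)\mid\xi(x)+\xi(y)]$. By (P1), $\|Z_2\|_\infty\le C/N$. Take $f=f_\Lambda$ with $\Lambda=\Lambda_{|x-z|+N+1}$. Apply the inequality to $Z_2$ under $\nu$ conditioned on the sites outside $b$, and to $Z_1$ under $\nu$ conditioned also on $\xi(x)+\xi(y)$. The conditional variances of $\sqrt f$ integrate to at most $C(G_x(\Lambda)+G_y(\Lambda))$ and $CD_b(\Lambda)$ respectively. Conclude by the Cauchy--Schwarz inequality.
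\end{proof}

\begin{lemma}\label{flow}
Let $A\subset[-N/8,N/8]^d$ with $2\le|A|\le C$. Let $\alpha:\T\to\R$ with $|\alpha|\le W$, and let $\ell\le N/16$ be a power of two. There are functions $Z(y)$ of the configuration such that
\begin{gather*}
\Big|E_\mu\Big[\sum_x\alpha(x)w_A(x)-\sum_yZ(y)w^\ell(y)\Big]\Big|\le\frac CN\big(\ell\sqrt\cS+\sqrt{|W|}\big)\sqrt\cE,\\
\sum_y|Z(y)|\le\|\alpha\|_1,\qquad\sum_y\frac{E_\mu Z(y)^2}{W(y)}\le C\big(\cS+\ell^{-d}|W|\big).
\end{gather*}
In particular, if $\ell\ge N^{2/3}$ and $\epsilon\in(0,1]$,
\begin{equation}\label{quad}
\Big|E_\mu\sum_x\alpha(x)w_A(x)\Big|\le C\Big(\frac\ell N+\epsilon\Big)\cE+\frac C\epsilon|W|\big(N^{-2}+E_\mu\|w\|_{(\ell)}^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Translate $A$ so that a point maximising $v_1+\dots+v_d$ is at the origin. This changes $W$ by a bounded factor. Now $A=A'\cup\{0\}$, where $A'$ is nonempty and disjoint from the orthant $\{0,1,\dots\}^d$. Put $u(x)=\alpha(x)w_{A'}(x)$.

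We first claim that if $|\phi|\le k^{-d}$ and $\phi$ is supported in $\{0,\dots,k-1\}^d$, with $k\le N/4$, then
\begin{equation}\label{conc}
\sum_y\frac{E_\mu(\phi*u)(y)^2}{W(y)}\le C\big(\cS+k^{-d}|W|\big).
\end{equation}
The variable $X_y=(\phi*u)(y)/W(y)$ is centred under $\nu$. It depends on a set $Q_y$ of at most $|A|k^d$ sites, all within distance $N$ of $y$, and a flip changes it by at most $Ck^{-d}$. The bounded differences inequality \cite{blm} gives $\int\exp(k^dX_y^2/C)\,d\nu\le2$. By the entropy inequality, $E_\mu X_y^2\le Ck^{-d}(H_{Q_y}+1)$.

Each site belongs to at most $|A|k^d$ of the sets $Q_y$. As $\nu$ is a product measure, Shearer's inequality gives $\sum_{y:\,Q_y\subset\Lambda_n}H_{Q_y}\le|A|k^dH_{\Lambda_n}$. Since $W(y)\le C\sum_{n:\,Q_y\subset\Lambda_n}a_n$, the claim follows.

Take $Z=p_\ell*u$. The two bounds on $Z$ follow from $|u|\le|\alpha|$ and \eqref{conc}. With $\pi_k=p_k*p_k$ we have
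\[
\sum_yZ(y)w^\ell(y)=\sum_xu(x)\sum_v\pi_\ell(v)w(x+v).
\]
For dyadic $k<\ell$, the function $\pi_k-\pi_{2k}$ has sum zero, is bounded by $k^{-d}$, and lives on $\{0,\dots,4k-1\}^d$. Average it over this cube in one coordinate at a time, and take partial sums of the successive differences. This produces functions $\phi_{k,i}$ supported in the cube, with $|\phi_{k,i}|\le Ck^{1-d}$, such that for every $f$
\[
\sum_v(\pi_k-\pi_{2k})(v)f(v)=\sum_{i=1}^d\sum_v\phi_{k,i}(v)\big(f(v)-f(v+e_i)\big).
\]
Since $\pi_1=\delta_0$, the difference to be estimated equals
\[
\sum_{i,y}h_i(y)\big(w(y)-w(y+e_i)\big),\qquad h_i=\sum_{k<\ell}\phi_{k,i}*u .
\]
Because $A'$ avoids the orthant, $h_i(y)$ does not depend on $\xi(y)$ or $\xi(y+e_i)$. By Minkowski's inequality and \eqref{conc},
\[
\Big(\sum_y\frac{E_\mu h_i(y)^2}{W(y)}\Big)^{1/2}\le C\sum_{k<\ell}k\big(\cS+k^{-d}|W|\big)^{1/2}\le C\big(\ell\sqrt\cS+\sqrt{|W|}\big),
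\]
where the sum is over dyadic $k$ and we used $d\ge3$. Lemma \ref{ibp} and \eqref{loc} give the first bound. Finally \eqref{quad} follows from \eqref{lsi}, Young's inequality and $\ell^{-d}\le N^{-2}$.
\end{proof}

Put $\omega(x)=w(x)/[\rho(x)(1-\rho(x))]$. For $b=\{x,y\}$,
\begin{equation}\label{jac}
J_b(\xi):=\frac{\nu(\xi^b)}{\nu(\xi)}=1+(\rho(y)-\rho(x))(\omega(x)-\omega(y))-(\rho(y)-\rho(x))^2\omega(x)\omega(y).
\end{equation}
In particular $|J_b-1|\le C/N$. The next lemma treats a bond that leaves a box.

\begin{lemma}\label{bdry}
Let $b=\{x,y\}$ with $x\in\Lambda_n$ and $y\notin\Lambda_n$, and let $X=(f^b_{\Lambda_n}/f_{\Lambda_n})^{1/2}$. Then
\[
N^2E_\mu[X^{a_n}-1]\le\frac{a_n}2N^2(\rho(y)-\rho(x))E_\mu\omega(x)+C\kappa W(b)\cE_b .
\]
\end{lemma}

\begin{proof}
Write $a=a_n$, $f=f_{\Lambda_n}$, $\bar f=f_{\Lambda_n\cup\{y\}}$ and $J=J_b$. We have $X(\xi^b)=1/X(\xi)$. The change of variables $\xi\mapsto\xi^b$ on $\{X<1\}$ gives
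\[
E_\mu[X^a-1]=\int_{X>1}\Big[\bar f(X^a+X^{-a}-2)+J(\bar f-\bar f^b)(1-X^{-a})+(1-J)\bar f(1-X^{-a})\Big]d\nu .
\]
On $\{X>1\}$ we have $f^b=f^x$, so $\int_{X>1}(f+\bar f)(X-1)^2d\nu\le2\bar G_x$. Moreover, for $X\ge1$,
\[
X^a+X^{-a}-2\le a^2(X-1)^2,\qquad0\le a(X-1)-(1-X^{-a})\le a(X-1)^2 .
\]
Hence the first term contributes at most $Ca^2\cE_b$. For the second, use
\[
(\bar f-\bar f^b)_+\le2\sqrt{\bar f}\,\Big|\sqrt{\bar f}-\sqrt{\bar f^b}\Big|
\]
and the Cauchy--Schwarz inequality. It contributes at most $CaN^{-1}\cE_b$.

For the third term, on $\{X>1\}$,
\[
\bar f(1-X^{-a})=\frac a2(f^b-f)+O\Big(a(f+\bar f)(X-1)^2+a\big(\sqrt{\bar f}-\sqrt f\big)^2\Big).
\]
As $f$ lies between $\bar f$ and $\bar f^y$, the last square integrates to at most $\bar G_y$. So the third term equals, up to $CaN^{-1}\cE_b$,
\[
\frac a2\int_{X>1}(1-J)(f^b-f)\,d\nu=\frac a2\int(f^b-f)\,d\nu=\frac a2\int(J-1)f\,d\nu=\frac a2(\rho(y)-\rho(x))E_\mu\omega(x).
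\]
The first two equalities use the same change of variables. The last uses \eqref{jac} and the fact that $f$ does not depend on $\xi(y)$. To conclude, note that $a\le C\kappa W(b)/N$.
\end{proof}

\subsection{Specific entropy: Proof of Theorem \ref{dirichlet}}
\emph{Step 1: An entropy inequality under $\mathbb Q$.} Write $f_n=f_{\Lambda_n}$, and set
\[
\theta(s)=e^{-\gamma(t-s)},\qquad\Phi_s=\frac{\theta(s)}4\sum_na_n\log f_n .
\]
Let $\mathfrak L_s$ be the generator of $\xi$, with its predictable rates. For $s_0>0$, the exponential of
\[
\Phi_t(\xi_t)-\Phi_{s_0}(\xi_{s_0})-\int_{s_0}^t\big(\partial_s\Phi_s+e^{-\Phi_s}\mathfrak L_se^{\Phi_s}\big)(\xi_s)\,ds
\]
has mean one under $\mathbb P$. So this variable has mean at most $H(\mathbb Q|\mathbb P)\le\sqrt N$ under $\mathbb Q$. We have
\[
E_\mu\Phi_s=\frac\theta4\cS,\qquad E_\mu\partial_s\Phi_s=\frac\theta4(\gamma\cS-\mathcal R),\qquad\text{where }\ \mathcal R=E_\mu\sum_xW(x)\,\partial_s\rho(x)\,\omega(x).
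\]
A bond leaves at most one of the boxes $\Lambda_n$. We apply the inequality $e^{\sum\lambda_iy_i}-1\le\sum\lambda_i(e^{y_i}-1)$, valid for $\lambda_i\ge0$ with $\sum\lambda_i\le1$. We give weight $\theta a_n/2$ to each box containing the transition, and weight $\theta/2$ to the box that the bond leaves. This yields
\[
E_{\mathbb Q}[e^{-\Phi}\mathfrak L_se^\Phi]\le\frac\theta2(\Omega_1+\Omega_2+\Omega_3),
\]
where
\begin{gather*}
\Omega_1=N^2\sum_na_n\sum_{b\subset\Lambda_n}E_\mu\Big[\sqrt{f_n^b/f_n}-1\Big],\qquad\Omega_2=N^2\sum_n\sum_{b\text{ leaves }\Lambda_n}E_\mu\Big[(f_n^b/f_n)^{a_n/2}-1\Big],\\
\Omega_3=\sum_na_n\sum_{x\in\Lambda_n}E_{\mathbb Q}\Big[\lambda_x\Big(\sqrt{f_n^x/f_n}-1\Big)\Big],
\end{gather*}
and $\lambda_x$ is the rate \eqref{ctrl}. Using \eqref{lsi} and letting $s_0\downarrow0$,
\begin{equation}\label{master}
\int_0^t\frac\theta2\Big(\frac{\mathcal R}2-\Omega_1-\Omega_2-\Omega_3-\frac\gamma2\cS\Big)ds\le\sqrt N+Ce^{-\gamma t}|W| .
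\end{equation}

Below, a \emph{quadratic term} is a sum of at most $C$ expressions $E_\mu\sum_x\alpha(x)w_A(x)$ with $|\alpha|\le CW$ and $A$ as in Lemma \ref{flow}.

\smallskip\noindent
\emph{Step 2: Bound on $\Omega_1+\Omega_2$.} We use $X-1=\frac12(X^2-1)-\frac12(X-1)^2$. For $b\subset\Lambda_n$ it gives
\[
E_\mu\Big[\sqrt{f_n^b/f_n}-1\Big]=\tfrac12E_\mu[J_b-1]-\tfrac12D_b(\Lambda_n).
\]
By (P1), the last term of \eqref{jac} produces a quadratic term. The linear terms of \eqref{jac}, together with those of Lemma \ref{bdry}, add up to a full Laplacian at every site of every box. With \eqref{loc} we obtain
\[
\Omega_1+\Omega_2\le-\tfrac12N^2\cD+C\kappa\cE+\tfrac12E_\mu\sum_xW(x)\Delta_N\rho(x)\,\omega(x)+\text{a quadratic term}.
\]

\smallskip\noindent
\emph{Step 3: Bound on $\Omega_3$.} For $x\in\Lambda_n$ let
\[
\bar c_x=E_\nu[c_x\mid\xi|_{\Lambda_n}],\qquad\epsilon_{n,x}=\|c_x-\bar c_x\|_\infty,\qquad\bar\lambda_x=\bar c_x-(1-2\xi(x))r(s,x)\ge c_*/2 .
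\]
Replacing $\lambda_x$ by $\bar\lambda_x$ costs at most $(\epsilon_{n,x}+m)G_x(\Lambda_n)^{1/2}$. We have $\epsilon_{n,x}=0$ for $n\ge|x-z|+N$, and $\sum_n\epsilon_{n,x}\le C(1+\delta R)\le C$. Also $a_n\le W(x)/N$ when $x\in\Lambda_n$. By \eqref{loc} and Young's inequality, for any $\epsilon\in(0,1]$ the total cost is at most
\[
\epsilon\cE+C\epsilon^{-1}|W|(N^{-2}+m^2).
\]
The identity of Step 2 and the change of variables $\xi\mapsto\xi^x$ give
\[
E_\mu\Big[\bar\lambda_x\Big(\sqrt{f_n^x/f_n}-1\Big)\Big]\le-\frac{c_*}4G_x(\Lambda_n)+\frac12E_\mu\Big[\omega(x)\Big(E_\nu\big[j_x\mid\xi|_{\Lambda_n\setminus\{x\}}\big]-r(s,x)\Big)\Big].
\]
The conditional expectation is obtained from \eqref{expj} by keeping the sets $A$ with $x+A\subset\Lambda_n\setminus\{x\}$. After multiplication by $\omega(x)$ and summation, the nonempty sets form a quadratic term. Thus
\[
\Omega_3\le-\frac{c_*}4\cG+\epsilon\cE+\frac C\epsilon|W|(N^{-2}+m^2)+\frac12E_\mu\sum_xW(x)\big(\mathbb F(\rho)-r\big)(x)\,\omega(x)+\text{a quadratic term}.
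\]

\smallskip\noindent
\emph{Step 4: Conclusion.} By the definition of $r$, the linear terms of Steps 2 and 3 add up to $\mathcal R/2$. Let $c_1=\min(1/2,c_*/4)$. By \eqref{quad} with $\ell=\ell_2$ and by \eqref{lsi}, the bracket in \eqref{master} is at least
\[
\big(c_1-C(\kappa+\iota+\epsilon+\gamma)\big)\cE-C\epsilon^{-1}|W|\big(N^{-2}+m^2+E_\mu\|w\|_{(\ell_2)}^2\big).
\]
Fix $\kappa,\iota,\epsilon,\gamma$ so small that the coefficient of $\cE$ is at least $c_1/2$. Since $\sqrt N\le N^{d-2}$, the theorem follows. \qed

\subsection{Replacement lemma (proof of Lemma \ref{repl})}
Let $|\alpha|\le W$. By \eqref{expj},
\[
V(x)=\sum_{|A|\ge2}j_A(x)w_A(x)+\sum_vj_{\{v\}}(x)\big(w(x+v)-w(x)\big)+\Big(\sum_vj_{\{v\}}(x)-F'(\rho(x))\Big)w(x).
\]
Write $w(x+v)-w(x)$ as a sum of at most $d|v|$ nearest neighbour differences. Lemma \ref{ibp} with $h=1$, \eqref{deg1} and \eqref{loc} show that the last two terms contribute at most $CN^{-1}(|W|\cE)^{1/2}$ to $|E_\mu\sum_x\alpha(x)V(x)|$. For the first term use \eqref{quad} with $\ell=\ell_2$, or else Lemma \ref{flow} with $\ell=\ell_1$ and $\cS\le C|W|$. We get the two bounds
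\begin{align*}
\Big|E_\mu\sum_x\alpha(x)V(x)\Big|&\le C\cE+CN^d\big(N^{-2}+E_\mu\|w\|_{(\ell_2)}^2\big),\\
\Big|E_\mu\sum_x\alpha(x)V(x)\Big|&\le CN^{(d-1)/2}\sqrt\cE+C\|\alpha\|_1E_\mu\|w\|_{(\ell_1)} .
\end{align*}
Take $\alpha=N^d\psi_s/[\psi]$, integrate in $s$, and apply Theorem \ref{dirichlet}. For the second bound we only need its consequence $\int_{(t-2)_+}^t\cE\,ds\le CN^d$. It follows that $|E_{\mathbb Q}I(\psi)|$ is bounded by the right side of (i) with $\bar w^2$ replaced by $E_\mu\|w\|_{(\ell_2)}^2$. It is also bounded by the right side of (ii) with $\bar w$ replaced by $E_\mu\|w\|_{(\ell_1)}$.

Let $\mathcal A$ be an event with $\mathbb P(\mathcal A)\ge e^{-\sqrt N}$. These bounds apply to $\mathbb Q=(1-\epsilon)\mathbb P(\cdot\mid\mathcal A)+\epsilon\mathbb P$, and so, letting $\epsilon\downarrow0$, to $\mathbb P(\cdot\mid\mathcal A)$. Now let $\mathcal A$ be the event that the hypothesis of (i) holds and that $I(\psi)$ exceeds the right side of (i). If $\mathbb P(\mathcal A)\ge e^{-\sqrt N}$, we get a contradiction. The same argument applies to $-I(\psi)$ and to (ii). \qed

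\section{The process in large finite volume: Proof of Theorem \ref{track}}\label{sec:finite}

\subsection{Estimates for the linear equation}
Fix $t$ and $z$. For $\ell\le N$ put $\psi^\ell_s=\Pi(t,s)^*p_\ell(\cdot-z)$ and $u=t-s$. By \eqref{Y} and \eqref{rep}, each of $w_t^\ell(z)$ and $-g_t(z)$ is the sum of an initial term, a term $I(\psi)$ and a martingale term. For $w^\ell_t(z)$ the test function is $\psi=\chi(u)\psi^\ell_s$, and for $-g_t(z)$ it is $\psi=\chi'(u)\psi^1_s$.

\smallskip\noindent
\emph{The test functions.} For $u\le2$ we have $0\le\psi_s^\ell\le CP_up_\ell(\cdot-z)$. The usual random walk bounds give
\begin{equation}\label{kernel}
\|\psi_s^\ell\|_1\le C,\qquad\frac{N^d\psi_s^\ell}W\le C\Big(\frac N\ell\Big)^d,\qquad\frac{N^d\psi_s^\ell}W\le Cu^{-d/2}\ \text{ if }u\ge N^{-2}.
\end{equation}
Hence $[\psi]\le C$ for the test functions of $g_t(z)$ and of $w_t^{\ell_2}(z)$. Let $\tau=N^{-1/(d+2)}$. For $\ell=\ell_0$ or $\ell_1$ we discard the times with $u<\tau$. This changes $I(\psi)$ by at most $C\tau$, and leaves
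\begin{equation}\label{cut}
[\psi]\le C\tau^{-d/2}=C\tau N^{1/2}.
\end{equation}

\smallskip\noindent
\emph{The initial term.} It vanishes for $t\ge2$. By \eqref{init}, for any $\varphi$,
\[
\Big|\sum_x\varphi(x)w_0(x)\Big|\le\ell_0^{-d}\|\varphi\|_1+C\ell_0\sum_{x\sim y}|\varphi(x)-\varphi(y)| .
\]
So $\|w_0\|_{(\ell_1)}\le CN^{-1/4}$ and $\|P_sw_0\|_\infty\le CN^{-3/4}s^{-1/2}$ for $s\le2$. Duhamel's formula and Gronwall's lemma give $\int_0^2\|\Pi(s,0)w_0\|_\infty ds\le CN^{-3/4}$. By Duhamel's formula again, the initial terms of $w_t^{\ell_1}(z)$ and $g_t(z)$ are at most $CN^{-1/4}$.

\smallskip\noindent
\emph{The martingale term.} The propagator $\Pi$ is the tensor product of $\Pi_1$ and the heat semigroup in the other $d-1\ge2$ directions. By (P3), for $u\le2N^{2/3}$,
\[
\|\psi_s^\ell\|_2^2\le C'\ell^{-d}(1+u)^{-1},\qquad\|\psi_s^1\|_2^2\le C'N^{-d}u^{-1}\ \text{ if }u\ge1 .
\]
For the second bound, use the first unit of time to reduce the squared norm of the first factor to $C/N$. The backward equation for $\psi^\ell$ gives
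\[
\int_{s_1}^{s_2}N^2\sum_{x\sim y}\big(\psi^\ell_s(x)-\psi^\ell_s(y)\big)^2ds\le C\|\psi^\ell_{s_2}\|_2^2+C\int_{s_1}^{s_2}\|\psi_s^\ell\|_2^2\,ds .
\]
The martingale term of $w^\ell_t(z)$ therefore has predictable quadratic variation at most $C'\ell^{-d}\log N$, and jumps at most $C'\ell^{-d/2}$. For $g_t(z)$, note that $|\hat\chi'|\le CN^{-2/3}$ and that $\hat\chi'$ is supported in $[N^{2/3},2N^{2/3}]$. The corresponding bounds are $C'N^{-d-4/3}$ and $C'N^{-d/2-2/3}$.

A martingale with jumps at most $a$ and predictable quadratic variation at most $v$ exceeds $y$ with probability at most $\exp\{-y^2/(2v+2ay)\}$ \cite{vdg}. So, w.o.p., the martingale terms are bounded by
\begin{equation}\label{mart}
\ell^{-d/2}\log^3N\ \text{ for }w_t^\ell(z),\qquad N^{-13/6}\log^3N\ \text{ for }g_t(z).
\end{equation}

\smallskip\noindent
\emph{Discretisation of time.} W.o.p.\ $\xi$ makes at most $N^{7d+7}$ jumps in $[0,T]$. We have $\partial_tg=(\Delta_N+F'(\rho))g-Y[\chi'',\hat\chi'']$. By (P3), $g$ is then Lipschitz in time with a constant bounded by a fixed power of $N$. The same is true of $\rho$, by (P2).

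Choose an integer $p$ so large that, w.o.p., each interval of the grid $N^{-p}\Z\cap[0,T]$ contains at most $\log N$ jumps, and $g$ and $\rho$ vary by at most $N^{-3}$ on it. Then $\|w\|_{(\ell)}$ varies by at most $\ell^{-d}\log N+N^{-3}$ on such an interval. These variations are negligible compared with the bounds propagated below.

There are polynomially many pairs $(t,z)$ with $t$ in the grid. We may thus assume that \eqref{mart}, and the implications of Lemma \ref{repl} for the test functions and bounds used below, hold at all of them.

\subsection{The bootstrap}
\emph{Step 1: Bounded times.} Fix $T_1\ge2$ independent of $N$, and let $\bar w(s)=\sqrt\tau\,e^{C_1s}$. We claim that, for $C_1$ large,
\begin{equation}\label{boot1}
|g_s|\le m(s)/2,\qquad\|w_s\|_{(\ell_1)}\le\bar w(s)
\end{equation}
for all $s\le T_1$. This holds with room to spare at $s=0$. Suppose it holds up to a grid time $t\le T_1$. Then \eqref{rep} is valid. Lemma \ref{repl}(ii), \eqref{kernel}, \eqref{cut} and \eqref{mart} give
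\[
\|w_t\|_{(\ell_1)}+\|g_t\|_\infty\le CN^{-1/4}+C\tau+C\int_0^t\bar w(s)\,ds+N^{-1/2}\le\frac{\bar w(t)}2 .
\]
We have $\bar w(T_1)\to0$, while $m\ge m_0e^{-\beta T_1}$ on $[0,T_1]$. So \eqref{boot1} extends to the next grid time, which proves the claim.

\smallskip\noindent
\emph{Step 2: All times.} Let $\beta_*=\gamma/4$ and now let $\bar w(s)=m(s)+N^{-1}$. We claim that
\begin{equation}\label{boot2}
|g_s|\le m(s)/2,\qquad\|w_s\|_{(\ell_2)}\le\bar w(s)
\end{equation}
for all $s\le T$. As $\ell_1$ divides $\ell_2$, we have $\|w\|_{(\ell_2)}\le\|w\|_{(\ell_1)}$. So Step 1 gives \eqref{boot2} on any fixed bounded interval.

Suppose that \eqref{boot2} holds up to a grid time $t\ge T_1$. Since $m(s)\le m(t)e^{\beta(t-s)}$, Lemma \ref{repl}(i) bounds the terms $I(\psi)$ of $g_t(z)$ and $w_t^{\ell_2}(z)$ by
\[
C_2\big(e^{-\gamma t}+N^{-2}+m(t)^2\big),
\]
where $C_2\ge1$ depends only on $c^0,d,\rho_*$. Take $K_*=32C_2$ and $m_*=1/(64C_2)$. Then take $T_1$ such that $32C_2e^{-\gamma t}\le m_0e^{-\beta t}$ for $t\ge T_1$. The last display is at most $3m(t)/32$. The initial terms vanish. By \eqref{mart}, the martingale terms are $o(N^{-2})$ for $g_t$ and $o(N^{-1})$ for $w_t^{\ell_2}$. Hence $\|g_t\|_\infty\le m(t)/4$ and $\|w_t\|_{(\ell_2)}\le\bar w(t)/2$, and \eqref{boot2} extends to the next grid time.

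\smallskip\noindent
\emph{Step 3: The final time.} As $T\ge N^2$, we have $m(T)\le2K_0N^{-2}$. By \eqref{boot2}, Lemma \ref{repl}(i), \eqref{cut} and \eqref{mart},
\[
\|w_T\|_{(\ell_0)}\le C\tau+C\tau N^{-3/2}+\ell_0^{-d/2}\log^3N\le N^{-1/(d+3)} .
\]
Since $\ue_T\ge\xi_T$, Theorem \ref{track} follows. \qed

\section{Expanding profiles: Proof of Proposition \ref{expand}}\label{sec:profiles}

By (A3) there is a standing wave $U:\R\to(u_-,u_+)$, with $U''+F(U)=0$, $U'>0$ and $U(\pm\infty)=u_\pm$. All its derivatives decay exponentially.

The lower process dominates the stirred process whose spins turn to $1$ at rate $c_*/2$ and to $0$ at rate $\|c^0\|_\infty+3$. Started from the empty configuration, the latter has a Bernoulli law at time $1$, with a positive density depending only on $c^0$. So there is $\rho_1\in(0,u_-/2)$ such that, for any initial configuration, w.o.p.\ $\ue_1(B)\ge\rho_1$ for all blocks. We fix
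\[
\rho_*=\min\{\rho_1,\ (1-u_+)/2,\ 1/(1+\|U'\|_\infty)\},
\]
and take $\beta_*,m_*,K_*$ from Theorem \ref{track}.

\subsection{The homogeneous profile}
Let $m(t)=m_0e^{-\beta_*t}+K_*N^{-2}$ with $m_0=\min\{m_*,c_*/4,F(\rho_1)/2\}$. Let $\rho$ be constant in space, with
\[
\rho'=F(\rho)-m(t),\qquad\rho(0)=\rho_1 .
\]
Its residual is $r=m$, and it stays in $[\rho_1,u_-]$. Since $F>0$ on $[0,u_-)$, it enters and remains in any given neighbourhood of $u_-$ after a time bounded uniformly in $N$. As $F'(u_-)<0$, (P3) holds. Theorem \ref{track}, applied between the times $1$ and $T$, gives (a).

\subsection{The profile with two fronts}
Let $E=(1-U)U''+(U')^2$. An integration by parts gives
\[
\sigma:=\frac{\int EU'}{\int(U')^2}=\frac32\,\frac{\int(U')^3}{\int(U')^2}>0 .
\]
The operator $\partial^2+F'(U)$ is self-adjoint and Fredholm on $L^2(\R)$, with kernel spanned by $U'$. So there is $U_1$ with
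\begin{equation}\label{corr}
U_1''+F'(U)U_1+E=\sigma U' .
\end{equation}
Differentiating \eqref{corr} shows that $U_1$ lies in every Sobolev space $H^k(\R)$. Hence it tends to $0$ at infinity with all its derivatives. As $F'(u_\pm)<0$, there are $\lambda,\beta_1>0$ such that
\begin{equation}\label{fmc}
\lambda U'-F'(U)\ge4\beta_1\quad\text{on }\R .
\end{equation}

Put $\delta_N=KN^{-2}$ and $\beta=\min(\beta_1,\beta_*)$. For a small $q_0>0$, define $q$ and $\zeta$ by
\[
q(t)=q_0e^{-\beta t}+\frac{\sigma\delta_N}{2\lambda},\qquad\zeta'(t)=\sigma\delta_N-\lambda q(t),\qquad\zeta(0)=\frac L{2N}.
\]
Then $\zeta(t)=L/(2N)+\sigma\delta_Nt/2+O(1)$.

Let $X=x_1/N\in[-M/2N,M/2N)$. Let $\langle X\rangle$ be a smooth periodic function with Lipschitz constant $1$ and with derivatives up to order four bounded by an absolute constant. We require it to equal $|X|$ except within distance $1$ of $0$ and of $\pm M/2N$. Set
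\[
\rho(t,x)=u(t,X):=U(y)+\delta_NU_1(y)-q(t),\qquad y=\zeta(t)-\langle X\rangle .
\]
If $q_0\le u_-/4$, then $\rho$ takes values in $[\rho_*,1-\rho_*]$ and satisfies (P1). The first four space derivatives of $u$ are bounded by $C$. Where $\langle X\rangle\ne|X|$ we have $|y|\ge\sqrt N/3$, so the smoothing contributes only $o(N^{-2})$ below.

\smallskip\noindent
\emph{Verification of (P2).} We have $\Delta_N\rho=u''+O(N^{-2})$. By (A2), the first order term in the Taylor expansion of the contribution of $c^0$ to $\mathbb F(\rho)$ vanishes. So this contribution is $F(u)+O(N^{-2})$. With $\rho_\pm=\rho(t,x\pm Re_1)$, the two added terms in \eqref{rates} contribute
\[
\delta\big[\rho_++\rho_--\rho_+\rho_-+\rho^2-2\rho\big]=\delta_N\big[(1-u)u''+(u')^2\big]+o(N^{-2}).
\]
Now use $U''+F(U)=0$, \eqref{corr}, and the bounds $\delta_N\le Cq$ and $|\zeta'|\le Cq$. We find
\[
r=(\sigma\delta_N-\zeta')U'-qF'(U)+q'+O(q^2+N^{-2})=q\big(\lambda U'-F'(U)\big)+q'+O(q^2+N^{-2}).
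\]
For large $N$ the error is at most $C_3(q^2+N^{-2})$, where $C_3$ does not depend on $K$, $R$ or $q_0$.

Choose $q_0$ so small that $2C_3q_0\le\beta_1$, $\beta_1q_0\le m_*$ and $r\le c_*/2$. Choose $K_1$ so large that, for $K\ge K_1$,
\[
K_0:=\frac{\beta_1\sigma K}{2\lambda}\ge\max(K_*,C_3).
\]
By \eqref{fmc} and $q'\ge-\beta_1q$,
\[
r\ge\beta_1q(t)=\beta_1q_0e^{-\beta t}+K_0N^{-2}=:m(t).
\]

\smallskip\noindent
\emph{Verification of (P3).} Let $\Psi=U'(y)+N^{-1}>0$. From $U'''+F'(U)U'=0$ and \eqref{fmc},
\[
\big(\Delta_N+F'(U(y))\big)\Psi=\frac{F'(U(y))}N+O(N^{-2})\le\frac\lambda NU'(y)\le\frac\lambda N\Psi .
\]
Also $F'(\rho)\le F'(U(y))+Cq$. The matrix $\Delta_N+F'(\rho(t,\cdot))$ is symmetric, with nonnegative off-diagonal entries. By the Perron--Frobenius theorem, its top eigenvalue is at most $\lambda/N+Cq(t)$. The integral of this bound over any interval of length $2N^{2/3}$ is at most $C'$, which gives (P3).

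\smallskip\noindent
\emph{Proof of (b).} Take $\varepsilon_1=q_0/2$. At time $0$ we have $\rho\le u_+-q_0+o(1)$ everywhere, and $\rho\le u_--q_0+o(1)$ where $|x_1|\ge L$. So the hypothesis of (b) implies $\ue_0(B)\ge\rho(0,B)$ for all blocks. At time $T=N^3$ we have $\zeta(T)\ge\sigma KN/2$, which is much larger than $L/N$. Hence $\rho(T,x)=u_+-o(1)$ for $|x_1|\le2L$, and Theorem \ref{track} gives (b). \qed

\section{Phase coexistence in infinite volume}\label{sec:infinite}

\subsection{The coupled process}
We build the lower process on $\Z^d$ from independent Poisson marks attached to the sites. There are stirring marks of rate $N^2$ for each bond $\{x,x+e_i\}$, and flip marks of bounded rate carrying uniform variables. The marks in a cube also define the lower process on the corresponding torus.

Start the two processes from configurations that agree in the cube. A disagreement can only travel from the boundary along a chain of marks, increasing in time, whose successive sites are within distance $C'$. The expected number of chains of $k$ marks from a given site in time $T$ is at most $(C'N^2T)^k/k!$. Take $T=N^3$ and a cube of side at most $N^7$. Then w.o.p.\ no chain in the cube links its boundary to a site at distance $N^6/2$ or more from it. On this event, which depends only on the marks in the cube, the two processes agree at such sites up to time $T$.

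Fix a multiple $L\in[N^{3/2},2N^{3/2}]$ of $\ell_0$. Let $n=\lceil N^{9/2}\rceil$ and $L'=nL$. For $z\in\Z^d$ put $\bar z=(z_1L,z_2L',\dots,z_dL')$. Call $z$ \emph{good} for a configuration if
\begin{itemize}
\item every block in $\bar z+[-L,L)\times[-L',L')^{d-1}$ has density at least $u_+-\varepsilon$, and
\item every block in $\bar z+[-2L',2L')^d$ has density at least $u_--\varepsilon$.
\end{itemize}

Let $\mathcal N=\{0\}\times\{-1,0,1\}^{d-1}$, and suppose that all sites of $z+\mathcal N$ are good at time $kT$. Apply Proposition \ref{expand}(b) on the torus $\bar z+[-2L',2L')^d$, and Proposition \ref{expand}(a) on the torus $\bar z+[-4L',4L')^d$. By the coupling, w.o.p.\ both $z+e_1$ and $z-e_1$ are good at time $(k+1)T$.

Call $(z,k)$ \emph{bad} if $z+\mathcal N$ is good at time $kT$ and one of the events just used, on the tori or on chains of marks, fails. Given the past up to time $kT$, this depends only on the marks in $\bar z+[-4L',4L')^d$ during $(kT,(k+1)T]$. Its conditional probability is at most some $\epsilon_N$ that decays faster than any power of $N$. Consider $k'$ distinct pairs, such that those with the same time have sites more than $8n$ apart. By successive conditioning,
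\begin{equation}\label{bad}
\text{the probability that all $k'$ pairs are bad is at most }\epsilon_N^{k'} .
\end{equation}

\subsection{Proof of Theorem \ref{main}}
We use Toom's stability theorem in the following form.

\begin{theorem}[\cite{toom}]\label{toomthm}
Let $\mathcal T$ be a monotone, translation invariant, finite range map of $\{0,1\}^{\Z^d}$ into itself. Assume that it sends every configuration with finitely many zeros to the configuration $\mathbf 1$ in finitely many steps. For each $\varepsilon>0$ there is $p>0$ with the following property. Let $\mathfrak E$ be a random set of space-time points with $P(S\subset\mathfrak E)\le p^{|S|}$ for all finite $S$. If $X_0=\mathbf 1$ and $X_{i+1}(Z)\ge\mathcal T(X_i)(Z)$ whenever $(Z,i+1)\notin\mathfrak E$, then $P(X_i(Z)=0)\le\varepsilon$ for all $Z$ and $i$.
\end{theorem}

Let $\mathcal T(X)(Z)=1$ if and only if $X\equiv1$ on $Z-e_1+\mathcal N$ or $X\equiv1$ on $Z+e_1+\mathcal N$. Each application of $\mathcal T$ shortens the extent of a finite set of zeros in direction $e_1$ by at least two. So Theorem \ref{toomthm} applies, and $p$ does not depend on $N$.

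Start the lower process from $\mathbf 1$. Let $Q_Z=nZ+\{0,\dots,n-1\}^d$, and set $X_i(Z)=1$ if all $z\in Q_Z$ are good at time $inT$. Put $(Z,i+1)$ in $\mathfrak E$ if some $(z,k)$ is bad with
\[
z\in\bigcup_{|Z'-Z|\le1}Q_{Z'},\qquad in\le k<(i+1)n .
\]
Suppose that $(Z,i+1)\notin\mathfrak E$ and $X_i\equiv1$ on $Z\mp e_1+\mathcal N$. By induction on $l\le n$, at time $(in+l)T$ all sites of
\[
Q_{Z\mp e_1}\pm le_1+\big(\{0\}\times\{-(n-l),\dots,n-l\}^{d-1}\big)
\]
are good. Taking $l=n$ gives $X_{i+1}(Z)=1$.

A finite set $S$ has a subset of size at least $12^{-d}|S|$ whose space coordinates are congruent modulo $12$. For each of its points there are at most $3^dn^{d+1}$ choices of a bad pair. Every such choice satisfies the separation required in \eqref{bad}. Hence
\[
P(S\subset\mathfrak E)\le\big(3^dn^{d+1}\epsilon_N\big)^{12^{-d}|S|}\le p^{|S|}
\]
for large $N$. By Theorem \ref{toomthm} and translation invariance,
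\[
P(\ue_{inT}(0)=1)\ge(1-\varepsilon)(u_+-\varepsilon)\ge u_+-2\varepsilon\qquad\text{for all }i .
\]
By attractiveness $P(\ue_t(0)=1)$ is nonincreasing in $t$, so this bound holds at all times.

The process with flip rate $\tilde c$, started from $\mathbf 1$, dominates $\ue_t$. Any limit point $\mu^+$ of the time averages of its law is stationary and translation invariant \cite{lig}. It satisfies $\mu^+\{\eta(0)=1\}\ge u_+-2\varepsilon$.

Finally, exchange the spin values $0$ and $1$, and the first two coordinate axes. This turns $c$ into a rate of the form \eqref{rates}, built on a rate that satisfies (A1)--(A3) with stable zeros $1-u_+<1-u_-$. After enlarging $K_1$, the same argument gives $\mu^-$ with $\mu^-\{\eta(0)=1\}\le u_-+2\varepsilon$. As $\varepsilon$ is arbitrary, Theorem \ref{main} is proved. \qed

\end{document}
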